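\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,a4wide}
\usepackage{hyperref}

\title{Barycenters and fixed points without local convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46A16, 46A55, 47H10, 43A07, 22A15}
\keywords{compact convex set, non-locally convex space, barycenter, fixed
point, amenable group, compact monoid, centralizing conjecture}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}

\begin{document}

\begin{abstract}
Compact convex sets without extreme points were discovered by
J.~W.~Roberts in topological vector spaces which are not locally convex.
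The usual definition of the barycenter of a measure breaks down on such
sets. We prove that every Radon probability measure on a compact convex
subset of an arbitrary Hausdorff topological vector space can be given a
barycenter, in a way which is affine in the measure and natural for all
continuous affine maps. Consequently the fixed point theorems of Kakutani,
Day, Hahn and Ryll-Nardzewski hold without local convexity. We also obtain
the centralizing conjecture of Hofmann and Mostert for all compact affine
monoids, and for a second class of monoids defined by a metric condition;
the general conjecture is not settled. An explicit example shows that the
law of large numbers can fail on a compact convex set.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Compact convex sets without extreme points were discovered by
J.~W.~Roberts \cite{Roberts}, and they are studied at length in
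\cite{KPR}. They live in topological vector spaces which are not locally
convex, such as $L_p$ for $0<p<1$. The continuous affine functions on such
a set do not separate its points. So the equations
\[\ell(b)=\int\ell\,d\mu\qquad(\ell\text{ continuous and affine})\]
no longer determine a barycenter $b$ of a probability measure $\mu$.

Barycenters and extreme points are the two classical tools for finding a
common fixed point of a family of affine maps. Neither is needed for a
commuting family: the Markov--Kakutani theorem is proved with finite
averages and holds in any Hausdorff topological vector space
\cite[Section~V.10]{DS}. F{\o}lner sets extend this argument to groups
which are amenable as discrete groups. The other classical theorems assume
local convexity. These are the theorem of Kakutani on equicontinuous
groups \cite{Kakutani}, that of Day and Rickert on amenable topological
groups \cite{Day,Rickert}, that of Hahn on distal actions
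\cite{Hahn,Namioka}, and that of Ryll-Nardzewski \cite{RN}. As far as we
know, it has remained open whether the assumption is necessary, already
for a continuous affine action of $SO(3)$. This group is compact, but it
is not amenable as a discrete group.

For Kakutani's theorem, the question is an instance of an old problem about
compact semigroups. The \emph{centralizing conjecture}, which goes back to
Hofmann and Mostert \cite{HM}, predicts that in a compact connected monoid
the centralizer of the group of units contains a continuum joining the
identity to the minimal ideal. The corresponding statement for a compact
connected abelian group of units is in \cite{HM}, left normal groups of
units are treated in \cite{HMi}, and \cite{Hunter} contains results in
finite dimension. For the monoid generated by a compact group of affine
maps and by the contracting homotheties, the conjecture says exactly that
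the group has a fixed point (Proposition~\ref{instance}).

We show here that local convexity can be removed from all four fixed point
theorems. The reason is that barycenters exist after all. For every compact
convex set $K$ we construct an affine map $\beta_K$ from the Radon
probability measures on $K$ to $K$, which sends $\delta_x$ to $x$ and
commutes with all continuous affine maps (Theorem~\ref{main}). Thus a family
of continuous affine self-maps has a common fixed point if and only if it
has a common invariant measure (Theorem~\ref{transfer}).

The construction starts from the average of $n$ independent samples of
$\mu$. Moving every sample a little may move the average a lot. On the
other hand, replacing a small \emph{proportion} of the samples by arbitrary
points moves it very little, and this forces the law of the average to
concentrate. The point near which it concentrates can wander as $n$ grows,
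so we take its limit along an ultrafilter.

The use of concentration of measure to produce fixed points is due to
Gromov and Milman \cite{GM}. Concentration for the Hamming distance was
applied to groups of measurable maps by Glasner and by Furstenberg and
Weiss \cite{Glasner}, then by Pestov \cite{Pestov} and by Pestov and
Schneider \cite{PS}. These are the closest arguments that we know. Their
conclusions cannot simply be quoted here, since nothing guarantees that the
average of a step function with values in $K$ is continuous for convergence
in measure.

As an application, the centralizing conjecture holds for every compact
affine monoid (Theorem~\ref{affine}). With random products instead of random
averages, it also holds for monoids having elements which contract by $\eps$
while staying within $o(\sqrt\eps)$ of the identity
(Theorem~\ref{diffusive}). We do not prove the conjecture in general.

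\subsection*{Outline of the paper}

Section~\ref{product} collects the elementary estimates on product measures
which are used later. The barycenter map is built in Section~\ref{bary},
and the fixed point theorems are deduced from it in Section~\ref{fixed}.
Section~\ref{monoid} deals with compact monoids. The two appendices show
that Theorem~\ref{main} cannot be improved in two natural directions: the
map $\beta_K$ is continuous only in the locally convex case
(Appendix~\ref{discont}), and the limit along an ultrafilter cannot be
replaced by an ordinary limit (Appendix~\ref{lln}).

\subsection*{Prerequisites}

Sections~\ref{product} and~\ref{bary} use only basic facts about Radon
measures on compact spaces. For non-locally convex spaces we refer to
\cite{KPR}, and for compact monoids to \cite{HM}. Three less elementary
results, due to Namioka, to Lawson, and to Lawson and Madison, are stated
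at the places where they are needed.

\subsection*{Notations}

Compact spaces are Hausdorff. Topological vector spaces are real and
Hausdorff, and they are never assumed to be locally convex unless this is
said. A \emph{compact convex set} is a non-empty compact convex subset of a
topological vector space. For a compact space $X$, the space of continuous
real functions is denoted by $C(X)$, and the space of Radon probability
measures by $P(X)$. The latter is compact for the weak$^*$ topology, and
$x\mapsto\delta_x$ embeds $X$ in it. Products of measures are Radon
products. By the Stone--Weierstrass theorem, the product map
$P(X)\times P(Y)\to P(X\times Y)$ is continuous. The standard deviation of
$f\in C(X)$ for $\nu\in P(X)$ is
\[\sigma_\nu(f)=\Big(\int f^2\,d\nu-\Big(\int f\,d\nu\Big)^2\Big)^{1/2}.\]
It is continuous in $\nu$. In $f$ it is a seminorm bounded by the supremum
norm. A non-principal ultrafilter $\U$ on the positive integers is fixed
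once and for all.

\section{About product measures}
\label{product}

Throughout this section, $X$ is a compact space and $\mu\in P(X)$. The
first estimate is the standard martingale bound for a function with bounded
differences (compare with \cite{ES}).

\begin{prop}[well-known]\label{variance}
Let $f\in C(X^n)$. Suppose that $|f(x)-f(y)|\leq c$ whenever $x$ and $y$
differ in one coordinate only. Then
$\sigma_{\mu^{\otimes n}}(f)\leq c\sqrt n$.
\end{prop}

\begin{proof}
Let $f_k(x_1,\dots,x_k)$ be the integral of $f$ over its last $n-k$
variables, and let $D_k=f_k-f_{k-1}$. The hypothesis gives $|D_k|\leq c$.
The function $D_k$ depends only on $x_1,\dots,x_k$ and its integral over
$x_k$ vanishes. So the $D_k$ are pairwise orthogonal in
$L_2(\mu^{\otimes n})$. Their sum is $f-\int f\,d\mu^{\otimes n}$, whose
square norm is therefore at most $nc^2$.
\end{proof}

\begin{nota}
For $x,y\in X^n$, let $h(x,y)=\frac1n\,\#\{i: x_i\neq y_i\}$.
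\end{nota}

\begin{prop}\label{concentration}
Let $f:X^n\to[0,1]$ be continuous and let $\eps,\delta>0$. Suppose that
$|f(x)-f(y)|\leq\eps$ whenever $h(x,y)\leq\delta$. Then
\[\sigma_{\mu^{\otimes n}}(f)\leq\eps+\frac1{\delta\sqrt n}.\]
\end{prop}

\begin{proof}
For $I\subset\{1,\dots,n\}$, let $m_I(x)$ be the minimum of $f(y)$ over all
$y$ which agree with $x$ outside $I$. It is a continuous function of $x$
because $X^I$ is compact. So the function
\[g(x)=\min_I\Big(m_I(x)+\frac{\#I}{\delta n}\Big)
      =\min_{y\in X^n}\Big(f(y)+\frac{h(x,y)}{\delta}\Big)\]
is continuous. Clearly $g\leq f$. If $h(x,y)\leq\delta$, then
$f(y)\geq f(x)-\eps$. Otherwise $f(y)+h(x,y)/\delta>1\geq f(x)$. Hence
$f-\eps\leq g\leq f$. Changing one coordinate of $x$ changes $g(x)$ by at
most $1/(\delta n)$, by the triangle inequality for $h$. It remains to
apply Proposition~\ref{variance} to $g$.
\end{proof}

\begin{prop}\label{dirac}
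Let $\nu\in P(X)$. If $\sigma_\nu(\phi)=0$ for all $\phi$ in a subset of
$C(X)$ which separates points, then $\nu$ is a Dirac measure.
\end{prop}

\begin{proof}
Each such $\phi$ is constant on the support of $\nu$. So the support has
only one point.
\end{proof}

\section{The barycenter map}
\label{bary}

\begin{nota}
Let $K$ be a compact convex set. Let $a_n:K^n\to K$ be the average
$a_n(x)=(x_1+\dots+x_n)/n$. For $\mu\in P(K)$, let
\[\boxed{\nu_n(\mu)=(a_n)_*(\mu^{\otimes n})\in P(K).}\]
\end{nota}

\begin{prop}\label{hamming}
Let $\phi\in C(K)$ and $\eps>0$. There exists $\delta>0$, independent of
$n$, such that $|\phi(a_n(x))-\phi(a_n(y))|\leq\eps$ for all $x,y\in K^n$
with $h(x,y)\leq\delta$.
\end{prop}

\begin{proof}
The function
\[(t,z,u,v)\mapsto\big|\phi((1-t)z+tu)-\phi((1-t)z+tv)\big|\]
is continuous on $[0,1]\times K^3$ and vanishes for $t=0$. Since $K^3$ is
compact, there exists $0<\delta<1$ such that it is at most $\eps$ for
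$t\leq\delta$. Suppose now that $0<t=h(x,y)\leq\delta$. Let $z$ be the
average of the coordinates on which $x$ and $y$ agree, and let $u$ and $v$
be the averages of the remaining coordinates of $x$ and of $y$. These three
points belong to $K$ by convexity. Moreover $a_n(x)=(1-t)z+tu$ and
$a_n(y)=(1-t)z+tv$.
\end{proof}

\begin{prop}\label{limit}
For every $\mu\in P(K)$, every cluster point of the sequence
$(\nu_n(\mu))_{n\geq1}$ is a Dirac measure.
\end{prop}

\begin{proof}
Let $\phi:K\to[0,1]$ be continuous, let $\eps>0$, and let $\delta$ be given
by Proposition~\ref{hamming}. By Proposition~\ref{concentration},
\[\sigma_{\nu_n(\mu)}(\phi)=\sigma_{\mu^{\otimes n}}(\phi\circ a_n)
\leq\eps+\frac1{\delta\sqrt n}.\]
So $\sigma_{\nu_n(\mu)}(\phi)$ tends to $0$. Hence $\sigma_\nu(\phi)=0$ for
every cluster point $\nu$, and Proposition~\ref{dirac} applies.
\end{proof}

\begin{defn}
The {\rm barycenter} of $\mu\in P(K)$ is the point $\beta_K(\mu)$ of $K$
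defined by
\[\boxed{\delta_{\beta_K(\mu)}=\lim_{n\to\U}\nu_n(\mu).}\]
\end{defn}

\begin{thm}\label{main}
The maps $\beta_K:P(K)\to K$, for $K$ running over all compact convex sets,
have the following properties:
\begin{enumerate}
\item $\beta_K(\delta_x)=x$ for every $x\in K$.
\item $\beta_L(T_*\mu)=T(\beta_K(\mu))$ for every continuous affine map
$T:K\to L$ and every $\mu\in P(K)$.
\item The map $\beta_K$ is affine.
\end{enumerate}
\end{thm}

\begin{proof}
The first assertion holds because $\nu_n(\delta_x)=\delta_x$. Since $T$
commutes with averages, one has $\nu_n(T_*\mu)=T_*\nu_n(\mu)$. The map $T_*$
is continuous, so it commutes with limits along $\U$. This is the second
assertion.

For the third one, write $\beta=\beta_K$ and take $\mu_0,\mu_1\in P(K)$.
For $t\in[0,1]$, let
\[\mu_t=(1-t)\mu_0+t\mu_1,\qquad x_t=(1-t)\beta(\mu_0)+t\beta(\mu_1).\]
We must show that $\beta(\mu_t)=x_t$, and we begin with $t=1/2$. Let
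\[\lambda_{n,k}=(a_{2n})_*\big(\mu_0^{\otimes k}\otimes
\mu_1^{\otimes(2n-k)}\big)\qquad(0\leq k\leq 2n).\]
Expanding the product and using the symmetry of $a_{2n}$, one obtains
\[\nu_{2n}(\mu_{1/2})=\sum_{k=0}^{2n}2^{-2n}\binom{2n}{k}\lambda_{n,k}.\]
Let $\phi:K\to[0,1]$ be continuous, and let $\eps$ and $\delta$ be as in
Proposition~\ref{hamming}. The product measures defining $\lambda_{n,k}$
and $\lambda_{n,n}$ differ in $|k-n|$ factors. So by Fubini's theorem, the
integrals of $\phi$ for $\lambda_{n,k}$ and for $\lambda_{n,n}$ differ by at
most $\eps$ when $|k-n|\leq2\delta n$. By Chebyshev's inequality, the other
values of $k$ have total weight at most $1/(8\delta^2n)$. Therefore
$\nu_{2n}(\mu_{1/2})-\lambda_{n,n}$ tends weak$^*$ to $0$. Now
\[\lambda_{n,n}=(a_2)_*\big(\nu_n(\mu_0)\otimes\nu_n(\mu_1)\big),\]
and the right-hand side is a continuous function of the pair
$(\nu_n(\mu_0),\nu_n(\mu_1))$. Hence
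\begin{equation}\label{double}
\lim_{n\to\U}\nu_{2n}(\mu_{1/2})=\delta_{x_{1/2}}.
\end{equation}
This holds for every pair of measures. For the pair $(\mu_{1/2},\mu_{1/2})$,
it says that the left-hand side of \eqref{double} is also equal to
$\delta_{\beta(\mu_{1/2})}$. So $\beta$ preserves midpoints. By iteration,
it preserves the convex combinations with dyadic coefficients.

Finally let $0<t<1$ and $s=2^{-k}$ with $k\geq1$. Choose a dyadic number
$t'\in[0,1]$ so close to $t$ that $t=(1-s)t'+st''$ with $t''\in[0,1]$. Then
\[\beta(\mu_t)=(1-s)x_{t'}+s\beta(\mu_{t''}),\qquad
x_t=(1-s)x_{t'}+sx_{t''}.\]
So $\beta(\mu_t)-x_t$ belongs to $2^{-k}(K-K)$ for all $k$. The set $K-K$ is
compact, hence bounded, and the ambient space is Hausdorff. Thus
$\beta(\mu_t)=x_t$.
\end{proof}

Note that $\beta_K(\mu)$ lies in the closed convex hull $K'$ of the support
of $\mu$, by Assertion~(2) applied to the inclusion $K'\subset K$. Moreover,
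a continuous affine function $\ell:K\to\R$ has the same integral for $\mu$
and for $\nu_n(\mu)$. So $\ell(\beta_K(\mu))=\int\ell\,d\mu$, and $\beta_K$
is the usual barycenter when the ambient space is locally convex.

\section{Fixed point theorems}
\label{fixed}

In this section, $K$ is a compact convex set. We recall that no local
convexity is assumed.

\begin{thm}\label{transfer}
Let $\Sigma$ be any set of continuous affine maps from $K$ to itself. Then
$\Sigma$ has a common fixed point if and only if there exists $\mu\in P(K)$
such that $T_*\mu=\mu$ for all $T\in\Sigma$.
\end{thm}

\begin{proof}
A fixed point gives an invariant Dirac measure. Conversely, if $\mu$ is
invariant, then Theorem~\ref{main} gives
$T(\beta_K(\mu))=\beta_K(T_*\mu)=\beta_K(\mu)$ for all $T\in\Sigma$.
\end{proof}

The second condition does not involve the convex structure of $K$. It can
therefore be checked by means of the locally convex theory. Recall that a
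topological group is \emph{amenable} if each of its jointly continuous
actions on a non-empty compact space has an invariant Radon probability
measure.

\begin{cor}[Compare with \cite{Day,Rickert}]\label{day}
A topological group is amenable if and only if each of its jointly
continuous affine actions on a compact convex set has a fixed point.
\end{cor}

\begin{proof}
The ``only if'' part is Theorem~\ref{transfer}. For the converse, an action
on a non-empty compact space $X$ induces a jointly continuous affine action
on the compact convex set $P(X)$.
\end{proof}

\begin{cor}[Compare with \cite{Kakutani}]\label{kakutani}
Every jointly continuous affine action of a compact group on $K$ has a
fixed point. Every equicontinuous group of affine homeomorphisms of $K$ has
a fixed point.
\end{cor}

\begin{proof}
The image of the Haar measure by an orbit map is invariant, so
Theorem~\ref{transfer} gives the first assertion. By Ascoli's theorem, the
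closure of an equicontinuous group for uniform convergence is a compact
group of homeomorphisms of $K$. Its elements are affine, and the second
assertion follows.
\end{proof}

For example, for $0<p<1$, every compact convex subset of $L_p(S^2)$ which is
invariant under rotations contains a constant function.

\begin{defn}
A semigroup $\Sigma$ of continuous self-maps of a compact space $Y$ is
{\rm distal} if, whenever $x,y\in Y$ and a net $(T_i)$ in $\Sigma$ are such
that $T_ix$ and $T_iy$ converge to the same point, one has $x=y$.
\end{defn}

We use the following theorem of Namioka \cite{Namioka}, which rests on
Furstenberg's analysis of distal flows \cite{Furstenberg}. \emph{A semigroup
of continuous affine self-maps of a compact convex subset of a locally
convex space has a fixed point if it is distal on some non-empty closed
invariant subset.}

\begin{cor}[Compare with \cite{Hahn,Namioka}]\label{hahn}
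Let $\Sigma$ be a semigroup of continuous affine self-maps of $K$. If
$\Sigma$ is distal on a non-empty closed invariant subset $Y$ of $K$, then
it has a fixed point in $K$.
\end{cor}

\begin{proof}
The semigroup acts on $P(Y)$, which lies in a locally convex space, and it
is distal on the set of Dirac measures. By Namioka's theorem there is an
invariant measure on $Y$. Apply Theorem~\ref{transfer}.
\end{proof}

\begin{defn}
A pseudometric $d$ on $K$, not necessarily continuous, {\rm fragments} $K$
if every non-empty closed subset of $K$ has non-empty relatively open
subsets of arbitrarily small $d$-diameter.
\end{defn}

A weakly compact subset of a locally convex space is fragmented by every
continuous seminorm. So the next statement contains Ryll-Nardzewski's
theorem. The reduction to the distal case is well known, see \cite{GMeg}.

\begin{cor}[Compare with \cite{RN}]
Let $\Sigma$ be a non-empty semigroup of continuous affine self-maps of $K$.
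Suppose that for all $x\neq y$ in $K$, there is a pseudometric $d$
fragmenting $K$ such that $\inf_{T\in\Sigma}d(Tx,Ty)>0$. Then $\Sigma$ has a
fixed point.
\end{cor}

\begin{proof}
Let $Y$ be a minimal non-empty closed invariant subset of $K$. By
Corollary~\ref{hahn}, it suffices to see that $\Sigma$ is distal on $Y$.
Suppose that $x\neq y$ are in $Y$ and that $T_ix$ and $T_iy$ both converge
to $z$. Take $d$ as in the statement, and a non-empty open subset $O$ of $Y$
whose $d$-diameter is less than $\inf_Td(Tx,Ty)$. The closure of $\Sigma z$
is $Y$ by minimality, so $Tz\in O$ for some $T\in\Sigma$. Then $TT_ix$ and
$TT_iy$ both lie in $O$ for large $i$, which is impossible.
\end{proof}

\section{Centralizers in compact monoids}
\label{monoid}

A compact monoid $S$ is always assumed to have a jointly continuous
multiplication. Its group of units $H(S)$ is a compact group, and it has a
unique minimal two-sided ideal $M(S)$ \cite{HM}.

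\begin{defn}
A compact monoid $S$ has the {\rm centralizing property} if the set
\[\{s\in S: hs=sh\text{ for all }h\in H(S)\}\]
contains a compact connected subset which contains $1$ and meets $M(S)$.
\end{defn}

The centralizing conjecture asserts that all compact connected monoids have
this property. We first explain its relation with Kakutani's theorem.

\begin{prop}\label{instance}
Let $K$ be a compact convex set, and let $G$ be a group of affine
homeomorphisms of $K$ which is compact for uniform convergence. The maps
\[x\mapsto(1-t)g(x)+ty\qquad(t\in[0,1],\ g\in G,\ y\in K)\]
form a compact connected monoid $S$. It has the centralizing property if and
only if $G$ has a fixed point. In particular, by Corollary~\ref{kakutani},
it always has this property.
\end{prop}

\begin{proof}
The set $S$ is closed under composition because the elements of $G$ are
affine. It is a continuous image of $[0,1]\times G\times K$, so it is
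compact. Letting $t$ increase to $1$ joins each element to a constant map,
so $S$ is connected. The constant maps form the minimal ideal. If an element
$s$ with $t>0$ is onto, then $K-K=s^n(K)-s^n(K)\subset(1-t)^n(K-K)$ for all
$n$, and $K$ is a point. Hence $H(S)=G$. A constant map commutes with $G$ if
and only if its value $y$ is fixed by $G$. In that case all the maps
$x\mapsto(1-t)x+ty$ commute with $G$, and they form a path from $1$ to
$M(S)$.
\end{proof}

A \emph{compact affine monoid} is a compact convex set with a structure of
compact monoid whose multiplication is affine in each variable.

\begin{thm}\label{affine}
Every compact affine monoid has the centralizing property.
\end{thm}

\begin{proof}
The compact group $H(S)\times H(S)$ acts affinely on $S$ by
$(h,k)\cdot s=hsk^{-1}$. By Corollary~\ref{kakutani}, there is $e\in S$ with
$he=e=eh$ for all $h\in H(S)$. Take $z\in M(S)$ and let $w=eze$. Then
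$w\in M(S)$ and $hw=w=wh$ for all $h\in H(S)$. Since the multiplication is
affine in each variable, every point of the segment $[1,w]$ commutes with
$H(S)$.
\end{proof}

In the absence of a convex structure, one can multiply random conjugates of
an element close to $1$. The square-root condition below is what makes these
products concentrate. A condition of the same type governs concentration for
submeasures in \cite{SS}.

\begin{defn}
A metric $d$ defining the topology of a compact monoid $S$ is
{\rm subinvariant} if $d(asb,atb)\leq d(s,t)$ for all $a,b,s,t\in S$. A
{\rm gauge} on $S$ is a lower semicontinuous function $\lambda:S\to[0,1]$
such that $\lambda(st)\leq\lambda(s)\lambda(t)$ and
$\lambda^{-1}(0)\subset M(S)$.
\end{defn}

\begin{thm}\label{diffusive}
Let $S$ be a compact monoid with a subinvariant metric $d$ and a gauge
$\lambda$. Suppose that there are $u_n\in S$ and $\eps_n\in(0,1]$ such that
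\[\lambda(u_n)\leq1-\eps_n\qquad\text{and}\qquad
\lim_{n\to\infty}\frac{d(u_n,1)^2}{\eps_n}=0.\]
Then $S$ has the centralizing property.
\end{thm}

\begin{proof}
Let $H=H(S)$ and $r_n=d(u_n,1)$. Then $r_n$ tends to $0$. Choose
$T_n\to\infty$ so slowly that $T_nr_n^2/\eps_n\to0$, and let
$N_n=\lceil T_n/\eps_n\rceil$. Then $N_n\eps_n\to\infty$ and
$N_nr_n^2\to0$. For $0\leq k\leq N_n$, let $\rho_{n,k}\in P(S)$ be the image
of the Haar measure of $H^k$ by the map
\[(h_1,\dots,h_k)\mapsto(h_1u_nh_1^{-1})\cdots(h_ku_nh_k^{-1}).\]
So $\rho_{n,0}=\delta_1$. Each $\rho_{n,k}$ is invariant under conjugation
by $H$, because conjugating by $h$ replaces each $h_i$ by $hh_i$. By
subinvariance, every factor is within $r_n$ of $1$, and changing one $h_i$
moves the product by at most $2r_n$. So Proposition~\ref{variance} gives
\begin{equation}\label{small}
\sigma_{\rho_{n,k}}(\phi)\leq2r_n\sqrt{N_n}
\end{equation}
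for every $1$-Lipschitz function $\phi:S\to\R$.

The topology of $P(S)$ is defined by the metric
$W(\rho,\rho')=\sup_\phi|\int\phi\,d\rho-\int\phi\,d\rho'|$, where $\phi$
runs over the $1$-Lipschitz functions. One has
$W(\rho_{n,k},\rho_{n,k+1})\leq r_n$. After passing to a subsequence, the
finite sets $C_n=\{\rho_{n,k}:0\leq k\leq N_n\}$ converge for the Hausdorff
distance to a compact subset $C$ of $P(S)$, and $\rho_{n,N_n}$ converges to
some $\rho\in C$. The set $C$ contains $\delta_1$. It is connected, since
$C_n$ is a chain with steps at most $r_n$ and therefore cannot, for large
$n$, approximate a union of two disjoint non-empty compact sets.

By \eqref{small} and Proposition~\ref{dirac}, all elements of $C$ are Dirac
measures. They are invariant under conjugation by $H$. So $C$ is identified
with a compact connected subset of the centralizer of $H$. Finally, one has
$\lambda(hu_nh^{-1})\leq\lambda(u_n)$, so $\rho_{n,N_n}$ is supported in the
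set $\{\lambda\leq e^{-N_n\eps_n}\}$. The sets $\{\lambda\leq c\}$ are
closed. Hence $\rho$ is supported in each of them for $c>0$, and thus in
$M(S)$.
\end{proof}

\begin{cor}
Let $(X,d)$ be a non-empty compact metric space. Suppose that there are
$\eps_n\in(0,1]$ and $(1-\eps_n)$-Lipschitz maps $u_n:X\to X$ such that
$\sup_xd(u_n(x),x)=o(\sqrt{\eps_n})$. Then some point of $X$ is fixed by all
isometries of $X$.
\end{cor}

\begin{proof}
The $1$-Lipschitz self-maps of $X$ form a compact monoid, and the uniform
metric is subinvariant. The units are the isometries, the minimal ideal
consists of the constant maps, and the Lipschitz constant is a gauge. By
Theorem~\ref{diffusive}, some constant map commutes with all isometries.
\end{proof}

This applies to a compact star-shaped subset of a $p$-normed space with
$1/2<p\leq1$, equipped with the metric $\|x-y\|^p$. Indeed, the homothety of
ratio $1-t$ about a center of the set is $(1-pt)$-Lipschitz and moves points
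by $O(t^p)$. The isometries need not be affine here.

Without a hypothesis of this kind, \eqref{small} gives no information. We do
not know whether every compact connected monoid with group of units $A_5$ or
$SO(3)$ has the centralizing property.

\appendix

\section{Discontinuity of the barycenter map}
\label{discont}

We use the following theorem of Lawson \cite{Lawson}. \emph{A compact convex
set in which every point has a basis of convex, not necessarily open,
neighborhoods is affinely homeomorphic to a subset of a locally convex
space.}

\begin{prop}
The map $\beta_K$ is continuous if and only if $K$ is affinely homeomorphic
to a subset of a locally convex space.
\end{prop}

\begin{proof}
In the locally convex case, $\beta_K$ is the usual barycenter, which is
continuous. Conversely, suppose that $\beta=\beta_K$ is continuous. Let
$x\in K$ and let $V$ be an open neighborhood of $x$. The fibre
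$F=\beta^{-1}(x)$ is compact and convex, and $P(K)$ lies in a locally convex
space. So there is a convex, relatively open subset $O$ of $P(K)$ with
$F\subset O\subset\beta^{-1}(V)$. The set $\beta(O)$ is convex and contained
in $V$. Since $\beta$ is onto, $\beta(O)$ contains
$K\setminus\beta(P(K)\setminus O)$, which is an open neighborhood of $x$.
Lawson's theorem then applies.
\end{proof}

In particular, by the Krein--Milman theorem, $\beta_K$ is discontinuous for
the sets of \cite{Roberts}.

\section{Failure of the law of large numbers}
\label{lln}

We construct a compact convex set on which $\beta_K$ depends on $\U$. The
idea of twisting a linear structure by logarithms comes from the twisted sums
of Ribe and of Kalton and Peck, for which see \cite{KPR}.

Let $\Omega=\{0,1\}^{\mathbb N}$. For a finite positive measure $w$ on
$\Omega$ and $j\geq1$, let $w_j(\omega)$ be the measure of the cylinder of
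length $j$ containing $\omega$. For two such measures $v,w$ and $L>0$, one
has
\begin{equation}\label{maximal}
w\big(\{\omega: v_j(\omega)>Lw_j(\omega)\text{ for some }j\}\big)
\leq v(\Omega)/L,
\end{equation}
because this set is a disjoint union of cylinders $B$ with $v(B)>Lw(B)$.
Suppose that $w$ is bounded by a multiple of $v$. By \eqref{maximal}, the
sequence $\log(v_j/w_j)$ is bounded $w$-almost everywhere. So the unimodular
function
\[c(v,w)=\exp\Big(i\sum_{j\geq1}\frac1{j^2}\log\frac{v_j}{w_j}\Big)\]
is defined $w$-almost everywhere. It satisfies $c(u,v)c(v,w)=c(u,w)$
whenever the left-hand side is defined. Moreover $c(tw,w)=t^{i\kappa}$ for
$t>0$, with $\kappa=\sum_jj^{-2}$.

Let $\mathcal C$ be the set of pairs $(w,r)$, where $w$ is a finite positive
measure and $r$ is a complex measure with $|r|\leq w$. It is equipped with
the weak$^*$ topology, for which it is metrizable, locally compact and
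$\sigma$-compact. Let $0\cdot(w,r)=(0,0)$ and, for $t>0$,
\begin{align*}
t\cdot(w,r)&=(tw,\ t^{1+i\kappa}r),\\
(w,r)+(w',r')&=\big(w+w',\ c(w+w',w)\,r+c(w+w',w')\,r'\big).
\end{align*}

\begin{prop}\label{cone}
The set $K=\{(w,r)\in\mathcal C:w(\Omega)=1\}$, with these operations, is a
compact convex subset of a topological vector space.
\end{prop}

\begin{proof}
By the identities for $c$, any bracketing of a sum with coefficients
$t_k>0$ gives
\begin{equation}\label{sum}
\sum_kt_k\cdot(w^k,r^k)=\Big(v,\ \sum_kt_k\,c(v,w^k)\,r^k\Big),
\qquad v=\sum_kt_kw^k.
\end{equation}
So $\mathcal C$ is a commutative monoid, and the action of $[0,\infty)$ is
associative and distributive in both variables. The addition is cancellative
because $c$ is unimodular. The action is clearly jointly continuous.

To see that the addition is continuous, fix a cylinder $A$ and a bound $N$
for $w(\Omega)$ and $w'(\Omega)$. We must show that
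$F=\int_Ac(w+w',w)\,dr$ is continuous in $(w,r,w')$. For $k$ greater than
the length of $A$, let $F_k$ be obtained by keeping only the first $k$ terms
of the series defining $c$. Then $F_k$ is a finite sum, indexed by the
cylinders $B\subset A$ of length $k$, of terms $\theta_B\,r(B)$ with
$|\theta_B|=1$. Such a term is continuous where $w(B)>0$. It is continuous
where $w(B)=0$ as well, because $|r(B)|\leq w(B)$. By \eqref{maximal} with
$L=k$, one has $0\leq\log((w+w')_j/w_j)\leq\log k$ for all $j$, outside a
set of $w$-measure at most $2N/k$. Hence
\[|F-F_k|\leq\frac{4N}{k}+\frac{N\log k}{k}.\]
So $F$ is a uniform limit of continuous functions.

We now follow Lawson and Madison \cite{LM}. Let $E$ be the quotient of
$\mathcal C\times\mathcal C$ by the closed congruence which identifies
$(a,b)$ with $(a',b')$ when $a+b'=a'+b$. Algebraically, $E$ is the vector
space of formal differences. Their theorem states that \emph{the quotient of
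a locally compact $\sigma$-compact Hausdorff topological semigroup by a
closed congruence is a Hausdorff topological semigroup.} So $E$ is Hausdorff
and its addition is continuous. The scalar multiplication is induced by the
continuous map
\[(t,a,b)\mapsto(t^+a+t^-b,\ t^+b+t^-a).\]
It is therefore continuous, $\R$ being locally compact. Finally, the map
$a\mapsto(a,0)$ from $K$ to $E$ is continuous, affine and one-to-one, and
$K$ is compact.
\end{proof}

\begin{thm}
For the set $K$ of Proposition~\ref{cone}, there exists $\mu\in P(K)$ such
that the sequence $\nu_n(\mu)$ does not converge. The point $\beta_K(\mu)$
takes uncountably many values as the ultrafilter varies.
\end{thm}

\begin{proof}
Let $\mu$ be the image of the coin-tossing measure by the continuous map
$\omega\mapsto(\delta_\omega,\delta_\omega)$. Consider the continuous
function $R(w,r)=r(\Omega)$ on $K$. Let $\omega^1,\dots,\omega^n$ be
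independent samples with $n\geq2$, and let
$w=\frac1n\sum_k\delta_{\omega^k}$. By \eqref{sum} and by symmetry,
\[\int R\,d\nu_n(\mu)=\mathbb E\,
\exp\Big(i\sum_{j\geq1}\frac1{j^2}\log w_j(\omega^1)\Big).\]
One has $nw_j(\omega^1)=1+B$, where $B$ is binomial with parameters $n-1$
and $2^{-j}$, and has mean $m=(n-1)2^{-j}$. Write
\[w_j(\omega^1)=p_{n,j}Y_{n,j},\qquad
p_{n,j}=2^{-j}+\frac{1-2^{-j}}n,\qquad Y_{n,j}=\frac{1+B}{1+m}.\]
Then $\mathbb E\,Y_{n,j}=1$, and
\[\mathbb E\,\frac1{1+B}=\frac{1-(1-2^{-j})^n}{n2^{-j}}\leq\min(1,1/m).\]
Since $(\log y)^2\leq y+1/y-2$ for all $y>0$, one obtains
\[\mathbb E\,(\log Y_{n,j})^2\leq(1+m)\min(1,1/m)-1=\min(m,1/m).\]
This bound is at most $1$, and it tends to $0$ as $n\to\infty$ with $j$
fixed. By dominated convergence,
$\sum_jj^{-2}\,\mathbb E\,|\log Y_{n,j}|$ tends to $0$. Hence
\[\lim_{n\to\infty}\Big(\int R\,d\nu_n(\mu)-e^{i\varphi_n}\Big)=0,
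\qquad\text{where }\varphi_n=\sum_{j\geq1}\frac1{j^2}\log p_{n,j}.\]
As $n$ grows, $p_{n,j}$ decreases to $2^{-j}$. Since $\sum_j1/j$ diverges,
$\varphi_n$ tends to $-\infty$ by monotone convergence. On the other hand,
$0\leq\varphi_n-\varphi_{n+1}\leq\kappa\log(1+1/n)$. So every point $z$ of
the unit circle is a cluster point of the sequence $e^{i\varphi_n}$. For a
non-principal ultrafilter along which this sequence tends to $z$, one has
$R(\beta_K(\mu))=z$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Day} M.~M. Day, Fixed-point theorems for compact convex sets,
\emph{Illinois J. Math.} 5 (1961), 585--590.

\bibitem{DS} N.~Dunford and J.~T. Schwartz, \emph{Linear operators, Part I},
Interscience, 1958.

\bibitem{ES} B.~Efron and C.~Stein, The jackknife estimate of variance,
\emph{Ann. Statist.} 9 (1981), 586--596.

\bibitem{Furstenberg} H.~Furstenberg, The structure of distal flows,
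\emph{Amer. J. Math.} 85 (1963), 477--515.

\bibitem{Glasner} E.~Glasner, On minimal actions of Polish groups,
\emph{Topology Appl.} 85 (1998), 119--125.

\bibitem{GMeg} E.~Glasner and M.~Megrelishvili, On fixed point theorems and
nonsensitivity, \emph{Israel J. Math.} 190 (2012), 289--305.

\bibitem{GM} M.~Gromov and V.~D. Milman, A topological application of the
isoperimetric inequality, \emph{Amer. J. Math.} 105 (1983), 843--854.

\bibitem{Hahn} F.~Hahn, A fixed-point theorem, \emph{Math. Systems Theory} 1
(1967), 55--57.

\bibitem{HMi} K.~H. Hofmann and M.~Mislove, The centralizing theorem for
left normal groups of units in compact monoids, \emph{Semigroup Forum} 3
(1971/72), 31--42.

\bibitem{HM} K.~H. Hofmann and P.~S. Mostert, \emph{Elements of compact
semigroups}, Charles E. Merrill, 1966.

\bibitem{Hunter} R.~P. Hunter, Certain idempotents lying in the centralizer
of the group of units, \emph{Proc. Amer. Math. Soc.} 71 (1978), 339--344.

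\bibitem{Kakutani} S.~Kakutani, Two fixed-point theorems concerning
bicompact convex sets, \emph{Proc. Imp. Acad. Tokyo} 14 (1938), 242--245.

\bibitem{KPR} N.~J. Kalton, N.~T. Peck and J.~W. Roberts, \emph{An
$F$-space sampler}, London Math. Soc. Lecture Note Ser. 89, Cambridge
University Press, 1984.

\bibitem{Lawson} J.~D. Lawson, Embeddings of compact convex sets and locally
compact cones, \emph{Pacific J. Math.} 66 (1976), 443--453.

\bibitem{LM} J.~D. Lawson and B.~Madison, On congruences and cones,
\emph{Math. Z.} 120 (1971), 18--24.

\bibitem{Namioka} I.~Namioka, Right topological groups, distal flows, and a
fixed-point theorem, \emph{Math. Systems Theory} 6 (1972), 193--209.

\bibitem{Pestov} V.~Pestov, Ramsey--Milman phenomenon, Urysohn metric
spaces, and extremely amenable groups, \emph{Israel J. Math.} 127 (2002),
317--357.

\bibitem{PS} V.~G. Pestov and F.~M. Schneider, On amenability and groups of
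measurable maps, \emph{J. Funct. Anal.} 273 (2017), 3859--3874.

\bibitem{Rickert} N.~W. Rickert, Amenable groups and groups with the fixed
point property, \emph{Trans. Amer. Math. Soc.} 127 (1967), 221--232.

\bibitem{Roberts} J.~W. Roberts, A compact convex set with no extreme
points, \emph{Studia Math.} 60 (1977), 255--266.

\bibitem{RN} C.~Ryll-Nardzewski, On fixed points of semigroups of
endomorphisms of linear spaces, in \emph{Proc. Fifth Berkeley Sympos. Math.
Statist. Probab.}, Vol.~II, Part~1, 1967, 55--61.

\bibitem{SS} F.~M. Schneider and S.~Solecki, Concentration of measure,
classification of submeasures, and dynamics of $L_0$, \emph{J. Funct. Anal.}
280 (2021); arXiv:1907.12686.

\end{thebibliography}

\end{document}
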